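# Cover times for random walks in a balanced random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to cover the torus $(\mathbb Z/N\mathbb Z)^d$ by a random walk in an i.i.d., uniformly elliptic, balanced environment. In the plane we find a phase transition in the contrast $K$ of the environment, at $K_c=17+12\sqrt2$. For $K<K_c$, the law of Dembo, Peres, Rosen and Zeitouni holds, with the constant of the homogenized walk. For $K>K_c$ it fails, and the expected cover time is $N^2(\log N)^{\gamma+o(1)}$ with $\gamma=\pi/(4\arctan K^{-1/4})>2$. For $d\ge3$, every non-constant environment law changes the order $N^d\log N$ of simple random walk. We identify the new exponent through the fundamental solution of a Bellman equation.

## 1 Introduction and main results

### 1.1 The model

Let $d\ge2$ and $\kappa>0$, and let $\mu$ be a probability measure on
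$$\Big\{a\in[\kappa,1]^d:\ \sum_i a_i=1\Big\}.$$
We denote its support by $S$ and always assume that $S$ has more than one point. Under $\mathbb P$, the environment $\omega=(a(x))_{x\in\mathbb Z^d}$ is i.i.d. with marginal $\mu$. Given $\omega$, the walk $(X_n)$ jumps from $x$ to each of $x\pm e_i$ with probability $a_i(x)/2$. We write $\mathrm P_y$ and $\mathrm E_y$ for the quenched law and expectation when $X_0=y$.

The walk is a martingale, and it is in general not reversible. Lawler [La1] proved that for almost every $\omega$ it scales to a Brownian motion with a deterministic covariance matrix $\operatorname{diag}(\bar a_1,\dots,\bar a_d)$.

The restriction of $\omega$ to $\{0,\dots,N-1\}^d$ defines a walk on $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, for which we keep the same notation. With $H_x$ the hitting time of $x$, put
$$\mathcal T_N=\max_{x\in\mathbb T_N}H_x,\qquad t_{\rm cov}=\max_y\mathrm E_y[\mathcal T_N],\qquad t_{\rm hit}=\max_{x,y}\mathrm E_y[H_x].$$

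Some of our estimates are sharper under the following condition, which holds whenever $S$ is finite.

- Condition **A**: $S$ is contained in the convex hull of finitely many atoms of $\mu$.

### 1.2 Main results

For $d=2$, set
$$K=\frac{\max_{a\in S}a_1/a_2}{\min_{a\in S}a_1/a_2},\qquad K_c=(1+\sqrt2)^4=17+12\sqrt2,\qquad \Theta=\frac1{\pi\sqrt{\bar a_1\bar a_2}}.$$

**Theorem 1.1 (Quenched cover time, $d=2$).** *For $\mathbb P$-almost every $\omega$, the following holds as $N\to\infty$.*

*(i) If $K<K_c$, then*
$$\max_y\ \mathrm E_y\left|\frac{\mathcal T_N}{(N\log N)^2}-2\Theta\right|\longrightarrow0.$$

*(ii) If $K=K_c$, then $t_{\rm cov}\asymp(N\log N)^2$.*

*(iii) If $K>K_c$, then*
$$t_{\rm cov}=N^2(\log N)^{\gamma+o(1)},\qquad\gamma=\frac{\pi}{4\arctan (K^{-1/4})}>2 .$$
*Under* **A**, *one has $t_{\rm cov}\asymp N^2(\log N)^\gamma$.*

For example, let $a(x)$ be $(u,1-u)$ or $(1-u,u)$ with equal probability, where $0<u<1/2$. For every $u$, the walk has the same scaling limit as simple random walk. If $u>\sin^2(\pi/8)$, it also has the same cover time $\frac4\pi(N\log N)^2$ to leading order. If $u<\sin^2(\pi/8)$, the power of the logarithm is $\pi/(4\arcsin\sqrt u)$.

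In higher dimensions, the exponent comes from the Bellman equation
$$\min_{a\in S}\ \sum_{i=1}^da_i\,\partial_i^2\Phi=0\qquad\text{in }\mathbb R^d\setminus\{0\}.\tag{1.1}$$
By [ASS] and Lemma 3.1 below, there is a unique $\alpha>0$ for which (1.1) has a positive solution that is homogeneous of degree $-\alpha$. Moreover, $\alpha>d-2$.

**Theorem 1.2 (Quenched cover time, $d\ge3$).** *Let $\gamma=(\alpha+2)/d$, so that $\gamma>1$. For $\mathbb P$-almost every $\omega$,*
$$t_{\rm cov}=N^d(\log N)^{\gamma+o(1)}.$$
*Under* **A**, *one has $t_{\rm cov}\asymp N^d(\log N)^\gamma$.*

The exponents depend on $\mu$ only through $S$, so an arbitrarily small density of defects can change them. In all cases our bounds give $t_{\rm hit}=o(t_{\rm cov})$. By a theorem of Aldous [Al2], this implies $\mathcal T_N/t_{\rm cov}\to1$ in probability. We obtain a leading constant only in Theorem 1.1 (i), and we do not prove that one exists in the other cases.

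For simple random walk in $d\ge3$, the order $N^d\log N$ goes back to Aldous [Al1], and Belius [Be] found the fluctuations. The planar constant $4/\pi$ is due to Dembo, Peres, Rosen and Zeitouni [DPRZ]. Finer planar results include those of Belius and Kistler [BK] for Brownian motion, and of Abe [Ab] and Zhou [Zh] for simple random walk.

For reversible chains, Ding, Lee and Peres [DLP] determine the order of the cover time through the Gaussian free field. That method does not apply to our walk. Among non-reversible models, anomalous powers of the logarithm were found by Caputo and Quattropani [CQ] for the directed configuration model, which is locally a tree.

Quantitative homogenization for balanced walks was established by Guo, Peterson and Tran [GPT], following Armstrong and Smart [AS]. The work closest to ours is that of Guo and Tran [GT]; see also [AL, AFL] in the continuum. They compare the Green function with that of simple random walk, up to powers of a random radius with stretched exponential tails. Applied at all sites of $\mathbb T_N$, these bounds lose powers of $\log N$, which is the size of the effect studied here. To our knowledge, even the order of the cover time was unknown in every dimension $d\geq 2$.

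#### Plan of the paper and idea of the proofs

Section 2 lists the results that we quote. The proofs then separate two ranges of scales, divided at $r\asymp(\log N)^{1/d}$.

Below $r$, essentially every local configuration occurs somewhere in the torus. The configuration that best protects a site from visits solves a control problem, and it reduces the hitting probability to order $r^{-\alpha}$ (Section 3). Above $r$, mean sojourn times are close to their homogenized values around all sites simultaneously (Section 4).

Section 5 combines the two ranges. It gives all upper bounds and the anomalous lower bounds. The sharp planar lower bound is proved in Section 6.

### 1.3 Notation

We write $B(x,R)$ for the set of lattice points at Euclidean distance at most $R$ from $x$, and $B(R)=B(0,R)$. On the torus, $|y|$ is the distance from $y$ to $0$. The entrance and exit times of a set $V$ are $H_V$ and $\tau_V$. Put
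$$Lf(x)=\tfrac12\sum_ia_i(x)\big(f(x+e_i)+f(x-e_i)-2f(x)\big),\qquad \bar L=\tfrac12\sum_i\bar a_i\partial_i^2,$$
and $\|z\|^2=\sum_iz_i^2/\bar a_i$. All environments take values in $S$. The constants $c,C>0$ depend only on $d$ and $\mu$ unless we say otherwise, and $N$ is always large.

## 2 Results quoted from the literature

**Exit times.** Since $|X_n-y|^2-n$ is a martingale,
$$\ell^2\le\mathrm E_y[\tau_{B(y,\ell)}],\qquad\max_z\mathrm E_z[\tau_{B(y,\ell)}]\le(\ell+1)^2.\tag{2.1}$$

**Maximum principle and Harnack inequality** [La1, La2, KT]. In every environment, for $f\ge0$ and $R\ge1$,
$$\max_y\ \mathrm E_y\sum_{n<\tau_{B(R)}}f(X_n)\le CR\Big(\sum_{z\in B(R)}f(z)^d\Big)^{1/d}.\tag{2.2}$$
If $h\ge0$ and $Lh=0$ in $B(x,R)$, the Harnack inequality and the resulting Hölder estimate give, for $1\le\rho\le R/4$,
$$\max_{B(x,\rho)}h\le\big(1+C(\rho/R)^c\big)\min_{B(x,\rho)}h.\tag{2.3}$$

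**A rate of homogenization.** For a finite set $V$, let
$$D(V)=\max_{1\le i\le d}\ \max_{y\in V}\Big|\mathrm E_y\sum_{n<\tau_V}\big(a_i(X_n)-\bar a_i\big)\Big|.$$
This depends only on the environment in $V$. The strong Markov property gives $D(U)\le2D(V)$ for $U\subset V$. By the first proposition of [GPT, Section 2], there is $\delta_0\in(0,1]$ such that
$$\mathbb P\big(D(B(\ell))>C\ell^{2-\delta_0}\big)\le Ce^{-c\ell},\qquad \ell\ge 1.\tag{2.4}$$

**Fundamental solutions** [ASS, Theorem 3]. Equation (1.1) has a non-constant viscosity solution $\Phi$ that is bounded below on $\{0<|x|<1\}$ and bounded above on $\{|x|\ge1\}$. It is unique up to a positive factor and an additive constant. It can be chosen so that one of the following holds for all $t>0$:

- $\Phi(tx)=t^{-\alpha}\Phi(x)$ and $\alpha\Phi>0$, for some $\alpha\in(-1,\infty)\setminus\{0\}$;
- $\Phi(tx)=\Phi(x)-\log t$, in which case one sets $\alpha=0$.

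The equation is concave. By the Evans–Krylov theorem [CC, Chapter 6], $\Phi$ is therefore locally $C^{2,b}$ for some $b\in(0,1)$.

**Matthews' bounds** ([Ma]; [LP, Chapter 11]). For an irreducible Markov chain on $n$ states and a set $W$ of at least two states,
$$\min_{x\ne y\in W}\mathrm E_y[H_x]\cdot\log|W|\ \le\ t_{\rm cov}\ \le\ (1+\log n)\,t_{\rm hit}.\tag{2.5}$$
Reversibility is not required.

## 3 Hitting a point in the worst environment

### 3.1 The exponent

**Lemma 3.1.** *We have $\alpha>d-2$. If $d=2$, then*
$$\alpha+2=\frac{\pi}{2\arctan(K^{-1/4})}.$$
*In particular, for $d=2$, the numbers $\alpha-2$ and $K-K_c$ have the same sign.*

**Proof.** Let $d\ge3$ and fix $a\in S$. In the coordinates $z_i=x_i/\sqrt{a_i}$, the function $\Phi$ is subharmonic off the origin. If $m(t)$ denotes its mean over $\{|z|=t\}$, then $t^{d-1}m'(t)$ is non-decreasing. By homogeneity, $t^{d-1}m'(t)=-ct^{d-2-\alpha}$ with $c>0$. Hence $\alpha\ge d-2$.

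If equality holds, then $t^{d-1}m'(t)$ is constant, so $\Phi$ is harmonic in $z$. Being homogeneous of degree $2-d$, it is a multiple of $(\sum_ix_i^2/a_i)^{(2-d)/2}$. This determines $a$, and contradicts the assumption that $S$ has two points.

Now let $d=2$. Let $t_-<t_+$ be the extreme values of $a_1/a_2$ on $S$, and put $k=\sqrt K>1$. In the coordinates $x=(t_-t_+)^{-1/4}x_1$ and $y=x_2$, equation (1.1) is equivalent to
$$\min\{u_{xx}+ku_{yy},\ ku_{xx}+u_{yy}\}=0.\tag{3.1}$$
Put $\theta=\arctan(k^{-1/2})<\pi/4$ and $\nu=\pi/(2\theta)-2>0$. On the sector $|y|\le x$, define
$$u=\operatorname{Re}\,(w^{-\nu}),\qquad w=x+iy/\sqrt k.$$
There $|\arg w|\le\theta$. Consequently $u>0$ and
$$u_{xx}=-ku_{yy}=\nu(\nu+1)\operatorname{Re}\,(w^{-\nu-2})\ge0,$$
which gives (3.1) in the sector.

On the diagonal $x=y$ we have $u_{xx}=u_{yy}=0$, because $(\nu+2)\theta=\pi/2$. Euler's identity for $u_x$ and $u_y$ then gives $u_x=u_y=-xu_{xy}/(\nu+1)$ there. Thus the gradient and the Hessian on the diagonal are invariant under exchanging $x$ and $y$.

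As $u$ is even in $y$, reflection in the two diagonals extends it to a positive $C^2$ solution on $\mathbb R^2\setminus\{0\}$, homogeneous of degree $-\nu$. Uniqueness gives $\alpha=\nu$. Finally, $\alpha=2$ means $K^{1/4}=\cot(\pi/8)=1+\sqrt2$. ∎

### 3.2 Shields

For $y\in\mathbb Z^d\setminus\{0\}$, choose a minimizer $a^*(y)\in S$ in (1.1) at the point $y$. Under **A**, choose it among the finitely many atoms in that condition. We call $x$ *$(s,\eta)$-shielded* if
$$|a(x+y)-a^*(y)|\le\eta\qquad\text{for all }0<|y|\le s.$$

**Lemma 3.2.** *(i) There is $M\ge2$ such that in every environment, for all large $\rho$ and all $y\in B(\rho)$,*
$$\mathrm P_y\big(H_0<\tau_{B(M\rho)}\big)\ge c\rho^{-\alpha}.$$

*(ii) Let $0<\alpha'<\alpha$, or assume* **A** *and let $\alpha'=\alpha$. There are $\eta\ge0$ and $C_1>0$, depending on $\alpha'$, with the following properties. For $s\ge1$, the origin is $(s,\eta)$-shielded with probability at least $\exp(-C_1s^d)$. On that event,*
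$$\mathrm P_y\big(H_0<\tau_{B(s)}\big)\le C_1|y|^{-\alpha'},\qquad0<|y|\le s.$$

**Proof.** Put
$$E(y)=\sum_ia_i(y)\,\partial_i^2\Phi(y),\qquad Q(y)=\sum_ia_i(y)\,(\partial_i\Phi(y))^2.$$
We have $E\ge0$ by (1.1). Also $\Phi(y)\asymp|y|^{-\alpha}$, and Euler's identity gives $Q(y)\asymp|y|^{-2\alpha-2}$. For fixed $t>0$, the function $\Phi^t$ is homogeneous and locally $C^{2,b}$. Hence, for $|y|\ge2$,
$$2L(\Phi^t)(y)=t\,\Phi^{t-1}E+t(t-1)\,\Phi^{t-2}Q+O_t\big(|y|^{-\alpha t-2-b}\big).\tag{3.2}$$

(i) Take $t=1+b/(2\alpha)$. By (3.2), there is $R_0\ge3$ such that
$$2L(\Phi+\Phi^t)(y)\ge c|y|^{-\alpha-2-b/2}-C|y|^{-\alpha-2-b}\ge0\qquad\text{for }|y|>R_0.$$
For $R_0<|y|\le\rho$, optional stopping gives
$$c\rho^{-\alpha}\le C\,\mathrm P_y\big(H_{B(R_0)}<\tau_{B(M\rho)}\big)+C(M\rho)^{-\alpha}.$$
Choose $M$ large enough to absorb the last term. From any point of $B(R_0)$, the walk reaches $0$ without leaving $B(R_0)$ with probability at least $(\kappa/2)^{dR_0}$. This proves (i).

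(ii) Under **A** and for $\alpha'=\alpha$, take $\eta=0$ and the same $t$. Then $E=0$ inside the shield. After enlarging $R_0$, the function $\Psi=\Phi-\Phi^t$ satisfies $L\Psi\le0$ for $R_0<|y|\le s$.

If $\alpha'<\alpha$, take $t=\alpha'/\alpha$ and $\Psi=\Phi^t$. Inside the shield, $E(y)\le C\eta|y|^{-\alpha-2}$. For small $\eta>0$ and large $R_0$, the negative middle term in (3.2) dominates, and again $L\Psi\le0$ for $R_0<|y|\le s$.

In both cases we may assume $\Psi(y)\asymp|y|^{-\alpha'}$ for $|y|\ge R_0-1$. Stopping at $H_{B(R_0)}\wedge\tau_{B(s)}$ gives the hitting estimate.

Each site meets the shielding requirement with probability bounded away from zero. For $\eta=0$ this follows from **A**, and for $\eta>0$ from the compactness of $S$. Independence gives the bound $\exp(-C_1s^d)$. ∎

## 4 Mean sojourn times and hitting of balls

### 4.1 Control above the scale $(\log N)^{1/d}$

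We first improve the probability in (2.4). We write a mean sojourn time as a sum over the steps of a coarse grained walk and apply Hoeffding's inequality, a technique used by Baur [Ba, Section 4] in a perturbative setting. Here the sum is controlled by (2.2). For a fixed accuracy, a bound of the following kind appears in [GPT, Section 2.2], where the argument is attributed to Berger.

**Lemma 4.1.** *There is $\delta\in(0,1]$ such that for $1\le r\le R$,*
$$\mathbb P\big(D(B(R))>CR^2(r/R)^\delta\big)\le C\exp(-cr^d).$$

**Proof.** Let $\ell=\lceil(R/r)^{1/2}\rceil$. For $z\in\ell\mathbb Z^d$, put $V_z=B(z,(d+1)\ell)$ and $\chi_z=\ell^{-2}D(V_z)$. Every ball $B(y,\ell)$ lies in some $V_z$. By (2.1) and (2.4),
$$\chi_z\le C,\qquad \mathbb E[\chi_z^d]\le C\ell^{-\delta_0}.$$
Set $f=\sum_z\chi_z1_{V_z}$.

Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first exit from $B(X_{\sigma_k},\ell)$ after $\sigma_k$. Write $(\mathcal G_n)$ for the filtration of the walk. If $B(X_{\sigma_k},\ell)\subset V_z$, then (2.1) gives
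$$\Big|\mathrm E_y\Big[\sum_{\sigma_k\le n<\sigma_{k+1}}(a_i(X_n)-\bar a_i)\,\Big|\,\mathcal G_{\sigma_k}\Big]\Big|\le2\ell^2\chi_z\le2\,\mathrm E_y\Big[\sum_{\sigma_k\le n<\sigma_{k+1}}f(X_n)\,\Big|\,\mathcal G_{\sigma_k}\Big].$$

Let $J$ be the first $k$ with $\sigma_k\ge\tau_{B(R)}$. Then $\{k<J\}\in\mathcal G_{\sigma_k}$ and $\sigma_J\le\tau_{B(R+\ell)}$. Also $\mathrm E_y[\sigma_J-\tau_{B(R)}]\le(\ell+1)^2$. Summing over $k<J$ and using (2.2), we obtain
$$D(B(R))\le C\ell^2+CR^2\Big(\frac1{|I|}\sum_{z\in I}\chi_z^d\Big)^{1/d}.\tag{4.1}$$
Here $I$ is the set of $z$ for which $V_z$ meets $B(R+\ell)$, and $|I|\asymp(R/\ell)^d$.

Split $I$ into boundedly many classes, within each of which the $V_z$ are disjoint. By Hoeffding's inequality in each class, the average in (4.1) is at most $C\ell^{-\delta_0}$ outside an event of probability $C\exp(-c|I|\ell^{-2\delta_0})$. Finally,
$$|I|\ell^{-2\delta_0}\ge cR^d\ell^{-2d}\ge cr^d,\qquad \ell^2\le4R^2(r/R).$$
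The lemma follows with $\delta=\delta_0/(2d)$. ∎

From now on, put
$$r=C_0(\log N)^{1/d},$$
where $C_0$ is a large constant. Apply Lemma 4.1 to all centers and integer radii, and use $D(U)\le2D(V)$ for the other radii. By a union bound and Borel–Cantelli, almost surely for all large $N$,
$$D(B(x,\ell))\le C\ell^2(r/\ell)^\delta\qquad\text{for all }x\in\mathbb T_N,\ r\le\ell\le N/4.\tag{4.2}$$

We assume (4.2) for the rest of the paper. It is invariant under translations of the torus, so the estimates stated below around $0$ hold around every site.

### 4.2 Hitting estimates for balls

**Proposition 4.1.** *There is a constant $M_0$ such that the following holds for $M_0r\le\rho<|y|$.*

*(i) If $d\ge3$, then*
$$cN^d\rho^{2-d}-CN^d|y|^{2-d}\le\mathrm E_y[H_{B(\rho)}]\le CN^d\rho^{2-d}.$$

*(ii) If $d=2$, then*
$$\big|\mathrm E_y[H_{B(\rho)}]-\Theta N^2\log(|y|/\rho)\big|\le CN^2.$$

*(iii) If $d=2$ and $|y|\le R\le N/8$, then*
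$$\big|\mathrm P_y\big(H_{B(\rho)}<\tau_{B(R)}\big)\log(R/\rho)-\log(R/|y|)\big|\le C.$$

As in [AL, GT], we use perturbations of the homogenized fundamental solution as barriers. We apply them to a coarse grained walk.

**Proof.** *One coarse step.* For $|y|\ge100r$, put $\ell(y)=(r|y|)^{1/2}$ and $\sigma=\tau_{B(y,\ell(y))}$. Then $r\le\ell(y)\le N/4$. Up to time $\sigma$, the walk stays within distance $|y|/5$ of $y$.

Suppose that $f$ is a function of a continuous variable with $|D^2f|\le A$ and $|D^3f|\le A/|y|$ within that distance of $y$. For $z\in B(y,\ell(y))$, Taylor's formula gives
$$Lf(z)=\bar Lf(y)+\tfrac12\sum_i(a_i(z)-\bar a_i)\,\partial_i^2f(y)+O\big(A\ell(y)/|y|\big).$$
Sum this along the path up to $\sigma$, and use (2.1) and (4.2). With $\varepsilon=\delta/4$, we get
$$\mathrm E_y[f(X_\sigma)]-f(y)=\Big(\bar Lf(y)+O\big(A(r/|y|)^{2\varepsilon}\big)\Big)\mathrm E_y[\sigma].\tag{4.3}$$
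The *coarse walk* is the chain obtained by iterating the step $y\mapsto X_\sigma$.

*Barriers.* Let $g$ solve $\bar Lg=\text{(unit mass at }0)-1$ on $(\mathbb R/\mathbb Z)^d$. It is smooth off $0$. Near $0$, it differs by a smooth function from $\Theta\log\|z\|$ if $d=2$, and from a negative multiple of $\|z\|^{2-d}$ if $d\ge3$.

Let $v$ be smooth and positive on $(\mathbb R/\mathbb Z)^d\setminus\{0\}$ and equal to $\|z\|^{2-d-\varepsilon}$ near $0$. Then $\bar Lv\ge c|z|^{-d-\varepsilon}-C$. Define
$$u(z)=N^2g(z/N),\qquad w(z)=N^2(r/N)^\varepsilon v(z/N).$$
With $\zeta=C(r/N)^\varepsilon$, we have off the origin
$$\bar Lu=-1,\qquad\bar Lw\ge c\,(N/|z|)^d(r/|z|)^\varepsilon-\zeta,\qquad0\le w\le CN^d|z|^{2-d}(r/|z|)^\varepsilon.$$
Formula (4.3) applies to $u\pm w$ with $A=C(N/|y|)^d$. If $M_0\ge100$ is large and $|y|\ge M_0r$, its error is absorbed by the positive term in the bound for $\bar Lw$. Thus
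$$\begin{aligned}\mathrm E_y[(u-w)(X_\sigma)]-(u-w)(y)&\le-(1-\zeta)\,\mathrm E_y[\sigma],\\ \mathrm E_y[(u+w)(X_\sigma)]-(u+w)(y)&\ge-(1+\zeta)\,\mathrm E_y[\sigma].\end{aligned}\tag{4.4}$$

*Proof of (i) and (ii).* Let $T=T(\rho)$ be the time, counted in steps of the original walk, at which the coarse walk first lies in $B(\rho)$. The first line of (4.4) shows that $\mathrm E_y[T]<\infty$. We have $4\rho/5\le|X_T|\le\rho$, and hence $w(X_T)\le CM_0^{-\varepsilon}N^d\rho^{2-d}$. Optional stopping in (4.4) gives
$$\big|\mathrm E_y[T]-u(y)+\mathrm E_y[u(X_T)]\big|\le\zeta\,\mathrm E_y[T]+CM_0^{-\varepsilon}N^d\rho^{2-d}.$$

For $d=2$, we have $u(z)=\Theta N^2\log(|z|/N)+O(N^2)$ and $\zeta\log N\to0$. For $d\ge3$, we have
$$cN^d|z|^{2-d}-CN^2\le-u(z)\le CN^d|z|^{2-d},$$
and $N^2\le CN^d|y|^{2-d}$. If $M_0$ is large, this proves (i) and (ii) with $T(\rho)$ in place of $H_{B(\rho)}$.

Now $H_{B(\rho)}\le T(\rho)$, and $H_{B(\rho)}\ge T(2\rho)$ if $|y|>2\rho$. For $|y|\le2\rho$, the lower bounds are trivial once $C$ is large. This proves (i) and (ii).

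*Proof of (iii).* Apply (4.3) with $A=C|y|^{-2}$ to
$$f_\pm(z)=\log\|z\|\pm(r/\|z\|)^\varepsilon.$$
For large $M_0$, the function $f_+$ is subharmonic and $f_-$ is superharmonic for the coarse walk in $\{M_0r\le|z|\le N/8\}$. Both equal $\log|z|+O(1)$. Let $P(\rho,R)$ be the probability that the coarse walk from $y$ enters $B(\rho)$ before it leaves $B(R)$. Optional stopping gives
$$P(\rho,R)\log(R/\rho)=\log(R/|y|)+O(1).$$
The probability in (iii) is at least $P(\rho,R/2)$ if $|y|\le R/2$, and at most $P(2\rho,R)$ if $|y|>2\rho$. In each remaining case the corresponding bound in (iii) is trivial. ∎

## 5 Hitting times of points

### 5.1 Upper and lower bounds

**Proposition 5.1.** *Almost surely, for all large $N$,*
$$t_{\rm hit}\le CN^dr^{\alpha+2-d}\quad(d\ge3),\qquad t_{\rm hit}\le\Theta N^2\log N+CN^2r^\alpha\quad(d=2).$$

**Proof.** Take the target to be $0$. Let $\rho=M_0r$ and $T_+=\max_{y\in B(\rho)}\mathrm E_y[H_0]$, which is finite by irreducibility.

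Start in $B(\rho)$, and run the walk until it hits $0$ or leaves $B(M\rho)$. This takes mean time at most $Cr^2$. By Lemma 3.2 (i), the walk hits $0$ first with probability at least $cr^{-\alpha}$. Otherwise it is at distance at most $M\rho+1$ from $0$. By Proposition 4.1, it then returns to $B(\rho)$ in mean time at most $CN^dr^{2-d}$, also when $d=2$. Therefore
$$T_+\le CN^dr^{2-d}+(1-cr^{-\alpha})\,T_+,$$
so $T_+\le CN^dr^{\alpha+2-d}$. For a general starting point $y$, add the bound on $\mathrm E_y[H_{B(\rho)}]$ from Proposition 4.1. ∎

**Proposition 5.2.** *Let $\alpha'$ be as in Lemma 3.2 (ii). Almost surely, for all large $N$, there is $W\subset\mathbb T_N$ with $|W|\ge\sqrt N$ such that*
$$\mathrm E_y[H_x]\ge c(\alpha')\,N^dr^{\alpha'+2-d}\qquad\text{for all distinct }x,y\in W.$$

**Proof.** In this proof, constants may depend on $\alpha'$. Put $s=(\log N/(4C_1))^{1/d}$, so that $s\asymp r$.

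Fix at least $cN$ sites at mutual distances at least $\sqrt N$. They are $(s,\eta)$-shielded independently, each with probability at least $N^{-1/4}$. Let $W$ be the set of shielded ones. By Chernoff's bound and Borel–Cantelli, $|W|\ge\sqrt N$ for all large $N$.

Translate a given $x\in W$ to $0$, and let $\rho=\max(M_0r,s)$. By Proposition 4.1, we can choose $R\ge2\rho$ with $R\asymp r$ such that
$$\mathrm E_z[H_{B(\rho)}]\ge cN^dr^{2-d}\qquad\text{for all }|z|>R.\tag{5.1}$$
The walk can enter $B(s/2)$ only through the layer $\Sigma=\{z:s/2-1<|z|\le s/2\}$. Set
$$q=\max_{z\in\Sigma}\mathrm P_z\big(H_0<\tau_{B(R)}\big).$$

Suppose that $s<|z|\le R$. Under $\mathrm P_z$, stop the martingale $X_n\cdot z/|z|$ when it is at most $s/2$ or when the walk leaves $B(R)$. This shows that the walk leaves $B(R)$ before entering $B(s/2)$ with probability at least $s/(2R+2)\ge c$.

Lemma 3.2 (ii) and the Markov property at $\tau_{B(s)}$ now give $q\le Cs^{-\alpha'}+(1-c)q$. Hence $q\le Cr^{-\alpha'}$.

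Let $T_-=\min_{|z|>R}\mathrm E_z[H_0]$. A walk started outside $B(R)$ must reach $\Sigma\subset B(\rho)$ before it hits $0$. From $\Sigma$, it leaves $B(R)$ before hitting $0$ with probability at least $1-q$. By (5.1),
$$T_-\ge cN^dr^{2-d}+(1-q)\,T_-.$$
Thus $T_-\ge cN^dr^{\alpha'+2-d}$. All other points of $W$ lie outside $B(R)$. ∎

### 5.2 Proof of Theorem 1.2 and of Theorem 1.1 (iii)

Put $\gamma=(\alpha+2)/d$. For $d=2$, this agrees with the value in Theorem 1.1, by Lemma 3.1. Recall that $r\asymp(\log N)^{1/d}$.

Proposition 5.2 and (2.5) give, in every dimension,
$$t_{\rm cov}\ge c(\alpha')\,N^d(\log N)^{(\alpha'+2)/d}.\tag{5.2}$$
Proposition 5.1 and (2.5) give $t_{\rm cov}\le CN^d(\log N)^\gamma$ for $d\ge3$. For $d=2$, they give
$$t_{\rm cov}\le(2\Theta+o(1))(N\log N)^2+CN^2(\log N)^\gamma.\tag{5.3}$$
If $K>K_c$, then $\gamma>2$, and the second term in (5.3) dominates.

Under **A**, take $\alpha'=\alpha$ in (5.2). In general, let $\alpha'\uparrow\alpha$ along a sequence. ∎

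## 6 The sharp lower bound in the plane

Let $d=2$. The following bound holds for every value of $K$.

**Proposition 6.1.** *For almost every $\omega$ and every $t<2\Theta$,*
$$\max_y\ \mathrm P_y\big(\mathcal T_N\le t(N\log N)^2\big)\longrightarrow0.$$

We count excursions across nested annuli, as in [DPRZ]. We use a bounded number of scales and conditional independence between disjoint balls, as Bolthausen, Deuschel and Giacomin [BDG] do for the Gaussian free field.

### 6.1 A tree of annuli

Fix $h\in(1,\sqrt2)$ and $\beta\in(0,1/2)$. Then fix an integer $m$ with $\beta^2m^2>15$. Finally, let $p\in(0,1/4)$ be small, as specified in Lemma 6.3. For $0\le j\le m$, put
$$\lambda=\frac{\log N}{m+3},\qquad R_j=Ne^{-(j+2)\lambda},\qquad\rho_j=R_je^{-p\lambda},\qquad n_j=\Big\lfloor\frac{(m-j)^2h^2\lambda}p\Big\rfloor.$$
For large $N$, all these radii lie between $M_0r$ and $N/16$. Note that $n_m=0$.

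Let $y$ be the starting point of the walk. All estimates below are uniform in $y$. With $c$ a small constant, we choose nodes as follows.

- The nodes of level $0$ are $Z_0=\lfloor ce^{4\lambda}\rfloor$ sites, at distance more than $3R_0$ from each other and from $y$.
- A node $v$ of level $j<m$ has $Z=\lfloor ce^{2(1-p)\lambda}\rfloor$ children. These are sites of $B(v,\rho_j/2)$ at mutual distances more than $3R_{j+1}$.

The balls $B(v,R_j+1)$ of a given level $j$ are disjoint. If $w$ is a child of $v$, then $B(w,R_{j+1}+1)\subset B(v,3\rho_j/4)$.

An *excursion* of a node $v$ of level $j$ is a piece of the path from an entrance into $B(v,\rho_j)$ to the next exit from $B(v,R_j)$. The following excursion of $v$ begins at the next entrance into $B(v,\rho_j)$. Each excursion of a child is contained in an excursion of its parent.

**Lemma 6.1.** *Let $T=(1-2\beta)\Theta N^2m^2h^2\lambda^2$. With probability tending to one, every node of level $0$ has begun at most $n_0$ excursions by time $T$.*

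**Proof.** Fix such a node $v$. Let $W_i$ be the time from the end of its $(i-1)$st excursion, or from time $0$ if $i=1$, to the start of its $i$th excursion.

By Proposition 4.1 (ii), the mean entrance time of $B(v,\rho_0)$ is at most $U=3\Theta N^2\lambda$ from any site. It is at least $\Theta N^2(p\lambda-C)$ from any site outside $B(v,R_0)$.

For this entrance time $H$, the inequality $H^2\le2\sum_{n<H}(H-n)$ and the Markov property give $\mathrm E_z[H^2]\le2U\,\mathrm E_z[H]$. With $\vartheta=\beta/U$, it follows that
$$\mathrm E_z[e^{-\vartheta H}]\le1-\vartheta\,\mathrm E_z[H]+\tfrac12\vartheta^2\,\mathrm E_z[H^2]\le\exp\big(-(1-\beta)\vartheta\,\mathrm E_z[H]\big).$$
By the strong Markov property,
$$\begin{aligned}\mathrm P_y(W_1+\dots+W_{n_0}\le T)&\le\exp\big(\vartheta T-(1-\beta)\vartheta\, n_0\Theta N^2(p\lambda-C)\big)\\&=\exp\big(-(\beta^2m^2h^2/3-o(1))\lambda\big)\le e^{-5\lambda}.\end{aligned}$$
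A union bound over the $Z_0\le e^{4\lambda}$ nodes finishes the proof. ∎

### 6.2 Passing to the next level

Put $q=p(1-p)$.

**Lemma 6.2.** *Let $w$ be a child of a node $v$ of level $j$, and let $\rho_j-1<|z-v|\le\rho_j$. Let $\xi$ be the number of excursions of $w$ before $\tau=\tau_{B(v,R_j)}$. For large $N$, every possible exit point $z'$ and every $k\ge1$,*
$$\mathrm P_z(\xi\ge k\mid X_\tau=z')\le p(1-q)^{k-1}.$$

**Proof.** Apply Proposition 4.1 (iii) around $w$, with radii $\rho_{j+1}$ and $2R_j$. The logarithm of their ratio is $(1+p)\lambda+O(1)$, and $B(v,R_j)\subset B(w,2R_j)$.

At the starting point, $\log(2R_j/|z-w|)=p\lambda+O(1)$. At the end of an excursion of $w$, the corresponding logarithm is $\lambda+O(1)$. Hence
$$\mathrm P_z(\xi\ge k)\le\Big(\frac p{1+p}+o(1)\Big)\Big(\frac1{1+p}+o(1)\Big)^{k-1},$$
where the error terms do not depend on $k$.

The function $x\mapsto\mathrm P_x(X_\tau=z')$ is $L$-harmonic in $B(v,R_j)$. By (2.3), it is constant on $B(v,\rho_j)$ up to a factor $1+o(1)$. The $k$th excursion of $w$ ends in this ball. By the Markov property at that time, conditioning on $X_\tau=z'$ changes the probability of $\{\xi\ge k\}$ by a single factor $1+o(1)$.

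The claim follows from $p/(1+p)<p$ and $1/(1+p)<1-q$. ∎

**Lemma 6.3.** *Let $\xi_1,\xi_2,\dots$ be i.i.d. non-negative integer variables with $P(\xi_1\ge k)=p(1-q)^{k-1}$ for $k\ge1$. If $p$ is small enough, depending on $h$ and $m$, then for large $N$ and all $j<m$,*
$$Z\cdot P\big(\xi_1+\dots+\xi_{n_j}\le n_{j+1}\big)\ge2.$$

**Proof.** Each $\xi_i$ is non-zero with probability $p$, and is then geometric with parameter $q$. A sum of $k$ such geometric variables is at most $n$ with probability $P(\operatorname{Bin}(n,q)\ge k)$. For every $k\ge0$, the probability in the lemma is therefore at least
$$P\big(\operatorname{Bin}(n_j,p)=k\big)\ P\big(\operatorname{Bin}(n_{j+1},q)=k\big).\tag{6.1}$$

Put $s=(m-j)h$, $s'=s-h$ and $k=\lfloor ss'\lambda\rfloor$. Suppose first that $s'>0$. Then $k/n_j$ and $k/n_{j+1}$ are at most $2p+o(1)$. We use Stirling's formula and the bound
$$P(\operatorname{Bin}(n,p)=k)\ge\frac{((n-k)p)^k}{k!}\,(1-p)^n.$$
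Up to errors $(O_m(p)+o(1))\lambda$, the logarithms of the two factors in (6.1) are at least
$$\lambda\big(ss'\log(s/s')+ss'-s^2\big)\qquad\text{and}\qquad\lambda\big(ss'\log(s'/s)+ss'-s'^2\big).$$
These add up to $-(s-s')^2\lambda=-h^2\lambda$. So (6.1) is at least $\exp(-(h^2+C_mp+o(1))\lambda)$, where $C_m$ depends only on $m$.

If $s'=0$, then (6.1) equals $(1-p)^{n_j}$, and the same bound holds. Since $h^2<2$, we can choose $p$ so small that $h^2+C_mp<2(1-p)$. The lemma follows from the definition of $Z$. ∎

### 6.3 Proof of Proposition 6.1

Call every node of level $0$ *good*. Call a child $w$ of a node $v$ of level $j$ *good* if $v$ is good and the first $n_j$ excursions of $v$ contain at most $n_{j+1}$ excursions of $w$. This definition refers to the whole infinite path, along which every node has infinitely many excursions.

Let $\mathcal F_j$ be generated by the pieces of the path outside the excursions of level $j$, including the endpoints of those excursions. No excursion of a smaller level begins or ends during an excursion of level $j$. Hence the set of good nodes of level $j$ is $\mathcal F_j$-measurable.

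By the strong Markov property, the excursions of level $j$ are independent given $\mathcal F_j$. Each is distributed as the walk from its initial point, conditioned on its exit point.

For a good node $v$ of level $j<m$, let $Y_v$ be its number of good children. It is a function of the first $n_j$ excursions of $v$, so the $Y_v$ are independent given $\mathcal F_j$. By Lemma 6.2, the numbers of excursions of a given child within these $n_j$ excursions are dominated by the variables $\xi_i$ of Lemma 6.3. Thus
$$\mathrm E_y[Y_v\mid\mathcal F_j]\ge2,\qquad\operatorname{Var}(Y_v\mid\mathcal F_j)\le Z\,\mathrm E_y[Y_v\mid\mathcal F_j],$$
where the second bound uses $Y_v\le Z$. On the event that level $j$ has at least $Z_0$ good nodes, Chebyshev's inequality gives
$$\mathrm P_y\Big(\sum_vY_v<Z_0\,\Big|\,\mathcal F_j\Big)\le\frac{2Z}{Z_0}\longrightarrow0.$$
Since $m$ is fixed, there is a good node $w$ of level $m$ with probability tending to one.

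Suppose that the event of Lemma 6.1 also occurs. By induction on $j$, the ancestor of $w$ at level $j$ has begun at most $n_j$ excursions by time $T$. As $n_m=0$, the site $w$ has not been visited by then. Hence, with probability tending to one,
$$\mathcal T_N>T=(1-2\beta)\,h^2\Big(\frac m{m+3}\Big)^2\Theta\,(N\log N)^2.$$
Taking $h$ close to $\sqrt2$, $\beta$ small and then $m$ large proves the proposition. ∎

### 6.4 Proof of Theorem 1.1 (i) and (ii)

If $K=K_c$, then $\gamma=2$, and (ii) follows from (5.3) and Proposition 6.1.

If $K<K_c$, then $\gamma<2$. Put $Y_N=\mathcal T_N/(2\Theta(N\log N)^2)$. By (5.3), $\limsup_N\max_y\mathrm E_y[Y_N]\le1$. By Proposition 6.1, $\max_y\mathrm E_y[(1-Y_N)_+]\to0$. Part (i) follows from the identity
$$|Y_N-1|=(Y_N-1)+2(1-Y_N)_+.\qquad∎$$
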